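\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cross}{\mathrm{cr}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
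\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SO}{\Sigma^{\infty}\Omega^{\infty}}
\DeclareMathOperator*{\colim}{colim}

\title{Spaces and Spectral Lie Algebras via the Commutative Cooperad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The Goodwillie derivatives of $\SO$ form the commutative cooperad,
  whose Koszul dual is the spectral Lie operad. We classify all Taylor
  towers of comonads on spectra that have these derivatives. At each
  prime there are exactly two, which describe simply connected spaces
  and spectral Lie algebras; integrally there is exactly one for each
  set of primes. This gives a characterization of the
  $\infty$-category of simply connected spaces.
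\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Operads encode algebraic structures, but they also occur as
\emph{invariants} of homotopy theories. The first instance was
Quillen's description of simply connected rational spaces by Lie
algebras and by cocommutative coalgebras \cite{Quillen}. Goodwillie
calculus shows that these two structures are already present
integrally: the derivatives of the identity functor of pointed spaces
form the \emph{spectral Lie operad} \cite{ChingBar}, which is Koszul
dual to the commutative cooperad formed by the derivatives of $\SO$
\cite{AroneChing}. Algebras over the same operad describe
$v_{n}$-periodic spaces \cite{HeutsVn}.

The natural language for these statements is that of symmetric
sequences. For sequences $A$ and $B$ of spectra, concentrated in
positive arities, the \emph{composition product} is
\[ (A \circ B)(k) \simeq \bigoplus_{\{I_{1},\ldots,I_{r}\}} A(r) \otimes
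  B(|I_{1}|) \otimes \cdots \otimes B(|I_{r}|), \]
where the sum runs over the partitions of $\{1,\ldots,k\}$.
Haugseng \cite{Haugseng} constructed this product
$\infty$-categorically\footnote{He writes the two factors in the
  opposite order.} and proved that its algebras are enriched
$\infty$-operads. He defined $\infty$-cooperads as its coalgebras and
obtained a bar-cobar adjunction, naming Goodwillie calculus as one of
the places where it should be used. The link is the chain rule
\cite{ChingChain,AroneChing,BlansBlom}, according to which derivatives
turn composition of functors into the composition product. If $\cX$ is
a homotopy theory whose stabilization is $\Sp$, then the derivatives of
the comonad $\Sigma^{\infty}_{\cX}\Omega^{\infty}_{\cX}$ therefore form a
cooperad, and its cobar construction is the operad of derivatives of
$\id_{\cX}$.

How much of $\cX$ does this cooperad remember? Rationally it determines
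the whole Taylor tower of the comonad. Integrally it does not. The
commutative cooperad arises both from the comonad $\SO$ of pointed
spaces and from the comonad
\[ \Sym(X) = \bigoplus_{k \geq 1} (X^{\otimes k})_{h\Sigma_{k}} \]
of spectral Lie algebras. What is missing is the data that glues the
layers of the tower together, and each stage of the tower calls for new
data of this kind, in the form of maps to Tate constructions. Already
the possible quadratic parts are indexed by
$\pi_{0}\bS^{t\Sigma_{2}}$, which is the ring of $2$-adic integers
\cite{Lin}. One might thus expect a large family of homotopy theories
with the same derivatives as spaces.

We show here that there is only one binary choice for each prime. We
treat Taylor towers as \emph{convergent} comonads on simply connected
spectra, that is, comonads with connective derivatives that are the
limits of their towers. Such a comonad $K$ is \emph{of Lie type} if its
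counit identifies $\partial_{1}K$ with $\bS$, if $\partial_{2}K \simeq
\bS$, and if the cocomposition maps
\[ \partial_{i+j}K \to \partial_{2}K \otimes \partial_{i}K \otimes
  \partial_{j}K \]
are equivalences. This holds in particular when the derivatives of $K$
form the commutative cooperad.

\begin{thm*}
  Up to equivalence, there is exactly one convergent comonad $K_{P}$ of
  Lie type for each set $P$ of primes, and there are no others. The
  localization of $K_{P}$ at $p$ is that of $\SO$ if $p \in P$, and
  that of $\Sym$ if $p \notin P$.
\end{thm*}

In other words, at a fixed prime, spaces and spectral Lie algebras are
the only two unstable homotopy theories governed by the Lie operad.
Being of Lie type amounts to a K\"unneth formula, and the two
possibilities are distinguished by whether every spectrum is a
suspension spectrum. So the theorem also characterizes the homotopy
theory of spaces:

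\begin{thm*}
  Let $U \colon \cX \to \Sp_{\geq 2}$ be a comonadic functor. Then
  $\cX$ is equivalent, over $\Sp_{\geq 2}$, to the $\infty$-category of
  simply connected pointed spaces if and only if
  \begin{enumerate}
  \item the comonad of $U$ is convergent and of Lie type,
  \item there is no prime $p$ such that $\Sigma^{2}H\bF_{p}$ lies in
    the essential image of $U$.
  \end{enumerate}
\end{thm*}

The first theorem also applies to homotopy theories whose Taylor towers
do not converge, and then it identifies the tower
(Remark~\ref{rmk:towers}). We do not treat cooperads other than the
commutative one.

\subsection{Overview of Results}
We do not compute any obstruction groups. The proof uses instead a
second monoidal structure on functors, namely \emph{Day convolution},
which on derivatives is the levelwise tensor product. It has three
steps.
\begin{itemize}
\item In \S\ref{subsec:smash} we show that a comonad $K$ of Lie type
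  comes from an adjunction whose left adjoint takes smash products to
  tensor products. This makes $K$ a non-unital commutative algebra for
  Day convolution, compatibly with its comonad structure.
\item In \S\ref{subsec:diag} we show that each derivative of this
  algebra is the ring $\bS$. It follows (\S\ref{subsec:rigid}) that
  algebra maps out of $K$ form a \emph{set}, and are determined by
  idempotents in the derivatives of the target. This applies to the
  gluing maps of the Taylor tower and to the comultiplication of $K$,
  so all higher coherence data disappears.
\item In \S\ref{subsec:unique} we determine the idempotents. The
  K\"unneth formula fixes all of them except one at each stage $n$. The
  remaining one can vary only along a linear factor of the functor
  $(X^{\otimes n})^{t\Sigma_{n}}$, and a non-zero such factor exists
  only when $n$ is prime.
\end{itemize}
This gives uniqueness (Theorem~\ref{thm:unique}). In
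\S\ref{sec:appl} we construct the comonads $K_{P}$ and deduce the two
theorems above, as Theorem~\ref{thm:main} and
Corollary~\ref{cor:recognition}. The material we need from Goodwillie
calculus is collected in \S\ref{sec:background}.

\subsection{Related Work}
Three lines of work are close to ours.

\subsubsection*{Classification of Taylor Towers}
The role of Tate constructions goes back to McCarthy \cite{McCarthy} and
Kuhn \cite{Kuhn}, and Arone and Ching \cite{AroneChingClass} classify
Taylor towers of functors by structure on their derivatives. The closest
precedent is the work of Heuts \cite{HeutsApprox}, who sets up a
stagewise classification of the Goodwillie towers of
$\infty$-categories with given derivatives. He shows that the tower is
unique when the relevant Tate constructions vanish, and he describes
simply connected spaces as coalgebras equipped with Tate diagonals and
infinitely many coherences. For the commutative cooperad the Tate
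constructions do not vanish, and to our knowledge the resulting
classification problem had not been solved.

\subsubsection*{Smash Products of Lie Algebras}
Blans and Heuts \cite{BlansHeuts} construct a smash product of spectral
Lie algebras and use it to characterize the Lie operad among
\emph{operads}. The idea that Lie derivatives should give rise to a
smash product is theirs. Our question is complementary, since we fix the
operad and vary the homotopy theory.

\subsubsection*{Day Convolution and the Tate Diagonal}
Day convolution of polynomial functors is studied by Ching
\cite{ChingDay} and by Arone, Barthel, Heard and Sanders \cite{ABHS}.
Nikolaus and Scholze \cite[\S III.1]{NikolausScholze} showed that the
Tate diagonal is unique once it is required to be lax symmetric
monoidal, and our rigidity argument is a non-unital relative of theirs.
Its mechanism, that a commutative algebra is rigid when it agrees with
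its topological Hochschild homology, is familiar from the \'etale theory
of Rognes \cite{Rognes}. Here no monoidal structure is assumed: we
extract it from the comonad.

\section{Background on Taylor Towers and Day Convolution}\label{sec:background}
We recall some calculus in \S\ref{subsec:calculus}, introduce comonads
of Lie type in \S\ref{subsec:comonads}, and review Day convolution in
\S\ref{subsec:day}.

\subsection{Review of Goodwillie Calculus}\label{subsec:calculus}
It is convenient to work over an arbitrary localization of the sphere.

\begin{notation}
  Fix a subring $\Lambda \subseteq \bQ$. We write $\Sp$ for the
  $\infty$-category of $\Lambda$-local spectra, $\bS$ for its unit, and
  $\Sp^{\omega}$ for its compact objects. A \emph{prime} is a prime
  number that is not invertible in $\Lambda$. Let $\cC := \Sp_{\geq 2}$
  and $\cJ := \cC \cap \Sp^{\omega}$, so that $\cC \simeq
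  \mathrm{Ind}(\cJ)$. A functor is \emph{finitary} if it preserves
  filtered colimits, and we identify finitary functors on $\cC$ with
  functors on $\cJ$. We write $\cE_{n}$ for the $\infty$-category of
  reduced $n$-excisive functors $\Sp^{\omega} \to \Sp$.
\end{notation}

We use the following facts. For (G1) and (G2) see \cite{Goodwillie} and
\cite[\S 6.1]{HA}.
\begin{enumerate}
\item[(G1)] Restriction identifies $\cE_{n}$ with the reduced
  $n$-excisive functors $\cJ \to \Sp$. Indeed, an $n$-excisive $F$
  agrees with Goodwillie's $T_{n}^{N}F$, whose value at $X$ is a finite
  limit of values of $F$ at sums of copies of $\Sigma^{N}X$. Thus every
  reduced $F \colon \cJ \to \Sp$ has approximations $P_{n}F \in
  \cE_{n}$.
\item[(G2)] The fibre of $P_{k}F \to P_{k-1}F$ is $D_{k}F(X) \simeq
  (\partial_{k}F \otimes X^{\otimes k})_{h\Sigma_{k}}$. Projecting to
  the cross-effect $\cross_{k}F$ and multilinearizing gives a natural
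  map
  \[ \ell \colon F(X_{1} \oplus \cdots \oplus X_{k}) \to \partial_{k}F
    \otimes X_{1} \otimes \cdots \otimes X_{k}. \]
  The functors $\partial_{1},\ldots,\partial_{n} \colon \cE_{n} \to
  \Sp$ preserve colimits and are jointly conservative. A functor of two
  variables has derivatives $\partial_{a,b}$ in the same way. For $a,b
  \geq 1$, those of $F(X \oplus Y)$ are $\partial_{a+b}F$, and those of
  $FX \otimes F'Y$ are $\partial_{a}F \otimes \partial_{b}F'$.
\item[(G3)] (The chain rule \cite{ChingChain}, \cite[Proposition
  3.1]{AroneChing}.) For reduced finitary $F$ and $G$ we have
  $P_{n}(FG) \simeq P_{n}(P_{n}F \circ P_{n}G)$. Given a partition $\pi
  = \{I_{1},\ldots,I_{r}\}$ of $\{1,\ldots,k\}$, put $X_{I} :=
  \bigoplus_{i \in I}X_{i}$. The composite
  \[ FG(X_{1} \oplus \cdots \oplus X_{k}) \to F\Bigl(\bigoplus_{s}
    GX_{I_{s}}\Bigr) \xrightarrow{\ell} \partial_{r}F \otimes
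    \bigotimes_{s} GX_{I_{s}} \]
  induces a natural map $c_{\pi} \colon \partial_{k}(FG) \to
  \partial_{r}F \otimes \bigotimes_{s}\partial_{|I_{s}|}G$, and these
  maps exhibit $\partial_{k}(FG)$ as the product of their targets. (By
  the first assertion and (G2) this reduces to the case $F(Y) =
  Y^{\otimes r}$, where it is the Leibniz rule.)
\item[(G4)] (\cite{McCarthy,Kuhn}.) For a spectrum $A$, the functor $H(X)
  = (A \otimes X^{\otimes n})^{h\Sigma_{n}}$ on $\Sp^{\omega}$ lies in
  $\cE_{n}$, and $D_{n}H \to H \to P_{n-1}H$ is the norm cofibre
  sequence
  \[ (A \otimes X^{\otimes n})_{h\Sigma_{n}} \to (A \otimes X^{\otimes
      n})^{h\Sigma_{n}} \to (A \otimes X^{\otimes n})^{t\Sigma_{n}}. \]
  Every map from an $(n-1)$-excisive functor to $H$ is null.
\end{enumerate}

\subsection{Comonads of Lie Type}\label{subsec:comonads}

\begin{defn}
  A reduced finitary functor $F \colon \cC \to \cC$ is
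  \emph{convergent} if its derivatives are connective and $F \simeq
  \lim_{n}P_{n}F$. We write $\cA$ for the $\infty$-category of
  convergent functors.
\end{defn}

If $F$ is convergent, then $F(X) \to P_{n}F(X)$ has $(2n+2)$-connective
fibre. Moreover, $F$ preserves the connectivity of maps, since its layers
do.

\begin{lemma}
  Convergent functors are closed under composition.
\end{lemma}
\begin{proof}
  If $F$ and $G$ are convergent, then $FG$ has connective derivatives by
  (G3), and $FG \to P_{n}F \circ P_{n}G$ has $(2n+2)$-connective fibre.
  The target is polynomial with connective derivatives, so its map to
  $P_{n}(P_{n}F \circ P_{n}G) \simeq P_{n}(FG)$ has $(2n+2)$-connective
  fibre as well.
\end{proof}

\begin{defn}
  A \emph{convergent comonad} is a coalgebra $(K,\delta,\epsilon)$ in
  the monoidal $\infty$-category $(\cA,\circ)$. Its
  \emph{cocomposition maps} are
  \[ \delta_{\pi} := c_{\pi} \circ \partial_{k}(\delta) \colon
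    \partial_{k}K \to \partial_{r}K \otimes
    \bigotimes_{s}\partial_{|I_{s}|}K. \]
  We say that $K$ is \emph{of Lie type} if $\epsilon$ induces an
  equivalence $P_{1}K \simeq \id$, the spectrum $\partial_{2}K$ is
  equivalent to $\bS$, and $\delta_{\pi}$ is an equivalence for every
  partition $\pi$ with two blocks.
\end{defn}

\begin{lemma}\label{lem:kunneth}
  The last condition holds if and only if the composite
  \[ K(X \oplus Y) \xrightarrow{\delta} KK(X \oplus Y) \to K(KX \oplus
    KY) \xrightarrow{\ell} \partial_{2}K \otimes KX \otimes KY \]
  induces an equivalence $\kappa \colon \cross_{2}K(X,Y) \to
  \partial_{2}K \otimes KX \otimes KY$ for all $X,Y \in \cC$.
\end{lemma}
\begin{proof}
  By definition, the derivatives $\partial_{a,b}$ of $\kappa$ are the
  maps $\delta_{\pi}$ for partitions with two blocks. The source and
  target of $\kappa$ are the limits of their Taylor towers in the pair
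  $(X,Y)$, by the connectivity estimate for $K$.
\end{proof}

\begin{ex}
  The comonad $\SO$ is convergent \cite{AhearnKuhn}. Its second
  cross-effect is $\Sigma^{\infty}(\Omega^{\infty}X \wedge
  \Omega^{\infty}Y)$, and by a triangle identity $\kappa$ is the usual
  equivalence with $\SO X \otimes \SO Y$. Hence $\SO$ is of Lie type.
\end{ex}

\begin{ex}
  Sending a symmetric sequence $A$ to the functor $\bigoplus_{k}(A(k)
  \otimes X^{\otimes k})_{h\Sigma_{k}}$ takes the composition product to
  composition of functors, and so takes cooperads to comonads
  \cite[\S 3]{HeutsKD}. The maps $\delta_{\pi}$ are then the structure
  maps of the cooperad. In particular, the commutative cooperad gives a
  convergent comonad $\Sym$ of Lie type.
\end{ex}

\begin{remark}\label{rmk:towers}
  By (G3), composition descends to each $\cE_{n}$, and $F \mapsto
  (P_{n}F)_{n}$ identifies $\cA$ with the full monoidal subcategory of
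  $\lim_{n}\cE_{n}$ on the towers with connective derivatives. Suppose
  that $\cX$ is a pointed compactly generated $\infty$-category with
  stabilization $\Sp$, and that
  $\Sigma^{\infty}_{\cX}\Omega^{\infty}_{\cX}$ has connective
  derivatives. Its Taylor tower is then a convergent comonad in our
  sense, whether or not it converges to
  $\Sigma^{\infty}_{\cX}\Omega^{\infty}_{\cX}$. The $\delta_{\pi}$ are
  the structure maps of the cooperad of derivatives, so this comonad is
  of Lie type if that cooperad is the commutative one.
\end{remark}

\subsection{Day Convolution}\label{subsec:day}

\begin{notation}
  From now on an \emph{algebra} is a non-unital commutative algebra,
  unless it is called unital. A \emph{lax functor} is a lax morphism of
  non-unital symmetric monoidal $\infty$-categories. Note that $\cC$ and
  $\cJ$ are such $\infty$-categories under $\otimes$.
\end{notation}

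\begin{propn}\label{propn:day}
  Day convolution induces a presentably symmetric monoidal structure on
  $\cE_{n}$, with the following properties.
  \begin{enumerate}
  \item The unit is $\one = P_{n}(\SO)$, and $\map(\one,F) \simeq
    F(\bS)$.
  \item For $k \leq n$ the functors $P_{k} \colon \cE_{n} \to \cE_{k}$
    and $\partial_{k} \colon \cE_{n} \to \Sp$ are symmetric monoidal.
    For $\partial_{k}$ the structure maps come from the projections
    $(\bigoplus_{i} X_{i}) \otimes (\bigoplus_{i} Y_{i}) \to
    \bigoplus_{i} X_{i} \otimes Y_{i}$.
  \item Algebras in $\cE_{n}$ are the lax functors $\cJ \to \Sp$ that
    are reduced and $n$-excisive, and $P_{n}$ lifts to a left adjoint of
    their inclusion into all reduced lax functors.
  \end{enumerate}
\end{propn}
\begin{proof}
  For (1) and (2) see \cite[\S 2]{ABHS} and \cite{ChingDay}; we recall
  the reason. The internal Hom from the functor corepresented by $Z$ to
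  $F$ is $F(Z \otimes -)$, which lies in $\cE_{n}$ if $F$ does. Hence the
  localizations are compatible with Day convolution. That the structure
  maps of $\partial_{k}$ are equivalences can be checked on the
  generators $\Sigma^{\infty}\Map(Z,-)$, whose $k$th derivative is the
  $k$th tensor power of the dual of $Z$.

  For (3), left Kan extension followed by localization is a non-unital
  symmetric monoidal functor $\Fun(\cJ,\Sp) \to \cE_{n}$. Its right
  adjoint is restriction, which is fully faithful by (G1). The claim
  follows on passing to algebras, since algebras for Day convolution are
  lax functors \cite[\S 2.2.6]{HA}.
\end{proof}

\begin{notation}\label{not:H}
  We write
  \[ H_{n}(X) := (X^{\otimes n})^{h\Sigma_{n}}, \qquad t_{n}(X) :=
    (X^{\otimes n})^{t\Sigma_{n}}. \]
  Then $H_{n}$ is a unital algebra in $\cE_{n}$, and $t_{n} \simeq
  P_{n-1}H_{n}$ is a unital algebra in $\cE_{n-1}$. By (G4), the map
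  $H_{n}(X_{1} \oplus \cdots \oplus X_{n}) \to X_{1} \otimes \cdots
  \otimes X_{n}$ identifies $\partial_{n}H_{n}$ with $\bS$, and by
  Proposition~\ref{propn:day}(2) this is an identification of rings. For
  a prime $p$ we define $H_{n,p}$ and $t_{n,p}$ in the same way, using
  $\bS_{(p)} \otimes X^{\otimes n}$.
\end{notation}

\begin{defn}
  Let $\cM$ be the $\infty$-category of lax functors $\cC \to \cC$ whose
  underlying functor is convergent. It is monoidal under composition,
  and the forgetful functor $\cM \to \cA$ is monoidal.
\end{defn}

\begin{lemma}\label{lem:mapsM}
  For $F,G \in \cM$ we have $\Map_{\cM}(F,G) \simeq
  \lim_{n}\Map(P_{n}F,P_{n}G)$, where the mapping spaces on the right
  are those of algebras in $\cE_{n}$.
\end{lemma}
\begin{proof}
  A finitary lax functor on $\cC$ is the operadic left Kan extension of
  its restriction to $\cJ$, so restriction is fully faithful on $\cM$.
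  Limits of lax functors are computed pointwise, so $G \simeq
  \lim_{n}P_{n}G$ as lax functors. Now apply
  Proposition~\ref{propn:day}(3).
\end{proof}

\section{Rigidity for Comonads of Lie Type}\label{sec:rigidity}
This section contains the main argument. We lift a comonad of Lie type
to $\cM$ in \S\ref{subsec:smash} and study the resulting algebra in
\S\ref{subsec:diag}. After two rigidity statements in
\S\ref{subsec:rigid}, we prove in \S\ref{subsec:unique} that the comonad
is determined by a set of primes.

\subsection{A Smash Product}\label{subsec:smash}
Let $K$ be a convergent comonad of Lie type. We first write $K$ as the
comonad of an adjunction with an $\infty$-category of presheaves, where
a coherent smash product is available for free.

\begin{construction}
  Choose an uncountable regular cardinal $\nu$ such that $K$ preserves
  $\nu$-compact objects. Let $U$ and $G$ be the forgetful and cofree
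  functors for $K$-coalgebras in $\cC$, and let $\cK$ be the full
  subcategory of coalgebras $GX$ with $X$ $\nu$-compact. This is an
  essentially small pointed $\infty$-category. Let $\cD$ be the
  $\infty$-category of reduced functors $\cK^{\op} \to \cS_{*}$, which is
  its free pointed cocompletion. Then $U$ extends to the left adjoint in
  an adjunction
  \[ L : \cD \rightleftarrows \cC : R. \]

  This adjunction factors through $K$-coalgebras, which gives a map of
  comonads $LR \to K$. If $X$ is $\nu$-compact then $RX$ is represented
  by $GX$, so this map is an equivalence at $X$. Both $R$ and $K$
  preserve $\nu$-filtered colimits, and therefore $LR \simeq K$ as
  comonads.

  The pointwise smash product is a non-unital symmetric monoidal
  structure on $\cD$, and it preserves colimits in each variable.
\end{construction}

\begin{propn}\label{propn:smash}
  The functor $L$ can be made a non-unital symmetric monoidal functor
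  $(\cD,\wedge) \to (\cC,\otimes)$. Consequently $K$ lifts to a
  coalgebra in $\cM$.
\end{propn}
\begin{proof}
  \emph{Step 1: a K\"unneth formula.} For $X,Y \in \cC$, the object $RX
  \wedge RY$ is the cofibre of $RX \vee RY \to RX \times RY \simeq R(X
  \oplus Y)$. Hence $L(RX \wedge RY) \simeq \cross_{2}K(X,Y)$. For $Z,Z'
  \in \cD$, the unit of the adjunction now gives a natural map
  \begin{equation}\label{eq:kunneth}
    L(Z \wedge Z') \to L(RLZ \wedge RLZ') \simeq \cross_{2}K(LZ,LZ') \to
    \partial_{2}K \otimes LZ \otimes LZ'.
  \end{equation}
  For $Z = RX$ and $Z' = RY$ this is the equivalence $\kappa$ of
  Lemma~\ref{lem:kunneth}. Its source and target preserve colimits in
  each variable, and the objects $RX$ generate $\cD$ under colimits, so
  \eqref{eq:kunneth} is always an equivalence.

  \emph{Step 2: stabilization.} Let $\cD^{\st} \simeq \cD \otimes \Sp$
  be the $\infty$-category of reduced functors $\cK^{\op} \to \Sp$, with
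  the pointwise tensor product. Then $\Sigma^{\infty} \colon \cD \to
  \cD^{\st}$ is non-unital symmetric monoidal, and $L \simeq
  L^{\st}\Sigma^{\infty}$ for a left adjoint $L^{\st} \colon \cD^{\st}
  \to \Sp$. Its right adjoint is $R^{\st}Y = \map(U(-),Y)$. Every $E \in
  \cD^{\st}$ is $\colim_{N}\Sigma^{-N}\SO\Sigma^{N}E$, so the counit is
  the map
  \[ L^{\st}R^{\st}Y \simeq \colim_{N}\Sigma^{-N}K(\tau_{\geq
      2}\Sigma^{N}Y) \to Y \]
  induced by $\epsilon$. Both sides are finitary in $Y$, and for compact
  $Y$ this is the equivalence $P_{1}K(Y) \to Y$. Thus $R^{\st}$ is fully
  faithful, and $L^{\st}$ is a localization.

  \emph{Step 3: the induced tensor product.} A functor on $\cD^{\st}
  \times \cD^{\st}$ with stable target that preserves colimits in each
  variable is determined by its restriction to $\cD \times \cD$. So
  \eqref{eq:kunneth}, together with $\partial_{2}K \simeq \bS$, gives a
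  natural equivalence $L^{\st}(E \otimes E') \simeq L^{\st}E \otimes
  L^{\st}E'$. In particular, the $L^{\st}$-equivalences are closed under
  tensoring with arbitrary objects. By \cite[Proposition 2.2.1.9]{HA}
  there is a non-unital symmetric monoidal structure $\otimes'$ on $\Sp$
  for which $L^{\st}$ is symmetric monoidal, and its underlying
  bifunctor is equivalent to $\otimes$.

  The object $\bS$ is a quasi-unit for $\otimes'$. By \cite[Corollary
  5.4.4.7]{HA}, $\otimes'$ therefore extends to a unital symmetric
  monoidal structure with unit $\bS$. The universal property of
  ($\Lambda$-local) spectra \cite[Corollary 4.8.2.19]{HA} gives a
  colimit-preserving symmetric monoidal functor $(\Sp,\otimes) \to
  (\Sp,\otimes')$. It takes $\bS$ to $\bS$, so its underlying functor is
  equivalent to the identity. Composing $L$ with its inverse proves the
  first claim.

  Finally, the right adjoint of a symmetric monoidal functor is lax, and
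  the unit and counit are maps of lax functors \cite[Corollary
  7.3.2.7]{HA}. Hence $LR$ is a coalgebra in $\cM$.
\end{proof}

For the rest of this section, each comonad of Lie type is equipped with
a lift obtained in this way. In particular, $P_{n}K$ is an algebra in
$\cE_{n}$.

\subsection{Diagonal Maps}\label{subsec:diag}

\begin{construction}
  For $X_{1},\ldots,X_{k} \in \cC$, applying $L$ to the map $\prod_{i}
  RX_{i} \to \bigwedge_{i}RX_{i}$ gives a natural map
  \[ \sigma_{k} \colon K(X_{1} \oplus \cdots \oplus X_{k}) \to KX_{1}
    \otimes \cdots \otimes KX_{k}. \]
  The smash product is the total cofibre of the cube of partial
  products, so $\sigma_{k}$ identifies its target with $\cross_{k}K$.
  As $P_{1}K \simeq \id$, the composite $\epsilon^{\otimes k}\sigma_{k}$
  induces an equivalence $\rho_{k} \colon \partial_{k}K \to \bS$. We put
  \[ 1_{k} := \rho_{k}^{-1}(1) \in \pi_{0}\partial_{k}K. \]
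\end{construction}

The maps $\sigma_{k}$ are associative: for a partition
$\{I_{1},\ldots,I_{r}\}$ we have
\begin{equation}\label{eq:assoc}
  \sigma_{k} \simeq (\sigma_{|I_{1}|} \otimes \cdots \otimes
  \sigma_{|I_{r}|}) \circ \sigma_{r}.
\end{equation}
In particular, on $\partial_{a,b}$ the map $\sigma_{2}$ takes $1_{a+b}$
to $1_{a} \otimes 1_{b}$.

\begin{lemma}\label{lem:cocomp}
  For every partition $\pi = \{I_{1},\ldots,I_{r}\}$ of
  $\{1,\ldots,k\}$ we have $\delta_{\pi}(1_{k}) = 1_{r} \otimes
  1_{|I_{1}|} \otimes \cdots \otimes 1_{|I_{r}|}$.
\end{lemma}
\begin{proof}
  By the definition of $\rho_{r}$, the map $(\rho_{r} \otimes \id)
  \circ \delta_{\pi}$ is induced by the composite
  \[ K\Bigl(\bigoplus_{s}X_{I_{s}}\Bigr) \to
    K\Bigl(\bigoplus_{s}KX_{I_{s}}\Bigr) \xrightarrow{\sigma_{r}}
    \bigotimes_{s}KKX_{I_{s}} \xrightarrow{\epsilon^{\otimes r}}
    \bigotimes_{s}KX_{I_{s}}. \]
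  The first map is $L$ applied to the product of the unit maps
  $RX_{I_{s}} \to RLRX_{I_{s}}$. By naturality of the map from products
  to smash products and a triangle identity, the composite is
  $\sigma_{r}$. Now use \eqref{eq:assoc}.
\end{proof}

\begin{construction}
  The diagonal $Z \to Z^{\wedge n}$ is a $\Sigma_{n}$-invariant
  transformation of symmetric monoidal endofunctors of pointed spaces,
  as one sees in pointed simplicial sets. Applying it pointwise in
  $\cD$, we obtain a $\Sigma_{n}$-invariant map of lax functors
  \[ KX = LRX \to L((RX)^{\wedge n}) \simeq (KX)^{\otimes n}
    \xrightarrow{\epsilon^{\otimes n}} X^{\otimes n}, \]
  and hence a map of lax functors $\Delta_{n} \colon K \to H_{n}$ on
  $\cJ$. For $k \geq 1$ we put
  \[ x_{n,k}(K) := \partial_{k}(\Delta_{n})(1_{k}) \in
    \pi_{0}\partial_{k}H_{n}. \]
  Note that the ring $\pi_{0}\partial_{k}H_{n}$ does not depend on $K$.
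  It is zero for $k > n$, and it is $\pi_{0}\partial_{k}t_{n}$ for $k <
  n$.
\end{construction}

\begin{propn}\label{propn:square}
  The map $\rho_{k} \colon \partial_{k}K \to \bS$ is an equivalence of
  algebras, so that $1_{k}$ is the unit of $\partial_{k}K$ and each
  $x_{n,k}(K)$ is idempotent. For $n \geq 2$ there is a pullback square
  of algebras in $\cE_{n}$
  \[
    \begin{tikzcd}
      P_{n}K \arrow{r}{\Delta_{n}} \arrow{d} & H_{n} \arrow{d} \\
      P_{n-1}K \arrow{r}{g_{n}} & t_{n},
    \end{tikzcd}
  \]
  where $g_{n} := P_{n-1}\Delta_{n}$.
\end{propn}
\begin{proof}
  The composite of $\Delta_{k}$ with the projection $H_{k}(X_{1} \oplus
  \cdots \oplus X_{k}) \to X_{1} \otimes \cdots \otimes X_{k}$ is
  $\epsilon^{\otimes k}\sigma_{k}$. Under the identification of
  Notation~\ref{not:H}, $\rho_{k}$ is therefore the algebra map
  $\partial_{k}(\Delta_{k})$. In particular $D_{n}(\Delta_{n})$ is an
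  equivalence, and this is the map between the vertical fibres of the
  square.
\end{proof}

\begin{lemma}\label{lem:recursion}
  For $2 \leq k < n$, the element $x_{n,k}(K)$ is a function of the
  elements $x_{i,a}(K)$ with $i < n$, and this function does not depend
  on $K$.
\end{lemma}
\begin{proof}
  We have $H_{n}(X \oplus Y) \simeq \bigoplus_{i+j=n}H_{i,j}(X,Y)$,
  where
  \[ H_{i,j}(X,Y) := (X^{\otimes i} \otimes Y^{\otimes j})^{h(\Sigma_{i}
      \times \Sigma_{j})}. \]
  The summands with $i = 0$ or $j = 0$ depend on one variable only, and
  so
  \[ \partial_{k}H_{n} \simeq \bigoplus_{i+j=n,\; i,j \geq 1}
    \partial_{1,k-1}H_{i,j}. \]
  For pointed spaces $Z$ and $Z'$ and $i,j \geq 1$, the composites
  \[ Z \times Z' \to (Z \times Z')^{\wedge n} \to Z^{\wedge i} \wedge
    Z'^{\wedge j}, \qquad Z \times Z' \to Z \wedge Z' \to Z^{\wedge i}
    \wedge Z'^{\wedge j} \]
  agree, naturally and $(\Sigma_{i} \times \Sigma_{j})$-equivariantly.
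  Taking $Z = RX$ and $Z' = RY$, we see that the $(i,j)$-component of
  $\Delta_{n}$ is
  \[ K(X \oplus Y) \xrightarrow{\sigma_{2}} KX \otimes KY
    \xrightarrow{\Delta_{i} \otimes \Delta_{j}} H_{i}X \otimes H_{j}Y
    \xrightarrow{\mu} H_{i,j}(X,Y), \]
  where $\mu$ is the canonical map. Hence the $(i,j)$-component of
  $x_{n,k}(K)$ is the image of $x_{i,1}(K) \otimes x_{j,k-1}(K)$ under
  $\partial_{1,k-1}(\mu)$.
\end{proof}

\subsection{Maps and Idempotents}\label{subsec:rigid}
Recall that for a unital algebra $E$ in spectra, the space of unital
maps $\bS \times \bS \to E$ is the set of idempotents in $\pi_{0}E$. We
now extend this to $\cE_{n}$.

\begin{propn}\label{propn:rigid}
  Let $B$ be an algebra in $\cE_{n}$ such that $\partial_{k}B \simeq
  \bS$ as algebras for all $k \leq n$, and let $A$ be any algebra in
  $\cE_{n}$. Then the space of algebra maps $B \to A$ is discrete, and
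  two such maps are homotopic if and only if they agree on
  $\pi_{0}\partial_{k}$ for all $k \leq n$.
\end{propn}
\begin{proof}
  Let $B_{+} = \one \oplus B$ be the unitalization. The space of algebra
  maps $B \to A$ is a fibre of $\Map(B_{+},A_{+}) \to \Map(B_{+},\one)$,
  where these are spaces of unital maps \cite[Proposition 5.4.4.10]{HA}.
  It therefore suffices to prove both claims for unital maps $B_{+} \to
  E$, with $E$ an arbitrary unital algebra.

  The functors $\partial_{k}$ are jointly conservative and preserve
  colimits of unital algebras, and $\partial_{k}B_{+} \simeq \bS \times
  \bS$. The map $\bS \times \bS \to S^{1} \otimes (\bS \times \bS)$ is an
  equivalence, since $\bS \times \bS$ corepresents a set-valued functor.
  Hence so is $B_{+} \to S^{1} \otimes B_{+}$. This says that the
  inclusion of constant loops identifies $\Map(B_{+},E)$ with its free
  loop space, and so this space is discrete.

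  Given $g,g' \colon B_{+} \to E$, let
  \[ u := E \otimes_{B_{+} \otimes B_{+}} B_{+} \]
  be their coequalizer. Let $e_{k},e'_{k} \in \pi_{0}\partial_{k}E$ be
  the images of the unit of $\partial_{k}B$, and consider the idempotent
  $d_{k} := (e_{k}-e'_{k})^{2}$. Then $\partial_{k}u$ is the coequalizer
  of two maps out of $\bS \times \bS$, which gives
  \begin{equation}\label{eq:coeq}
    \partial_{k}u \simeq (1-d_{k})\,\partial_{k}E.
  \end{equation}
  If $e_{k} = e'_{k}$ for all $k$, then $E \to u$ is an equivalence, and
  so $g \simeq g'$.
\end{proof}

\begin{lemma}\label{lem:tate}
  Let $n \geq 2$.
  \begin{enumerate}
  \item We have $t_{n} \simeq \prod_{p \leq n}t_{n,p}$ as unital
    algebras.
  \item For $p \leq n$, the ring $\pi_{0}t_{n,p}(\bS)$ is non-zero and
    local.
  \item For $p \leq n$, the functor $t_{n,p}$ is linear if and only if
    $n = p$.
  \end{enumerate}
\end{lemma}
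\begin{proof}
  For (1), note that $n!$ acts invertibly on the cofibre of $\bS \to
  \prod_{p \leq n}\bS_{(p)}$, so this cofibre contributes nothing to the
  Tate construction.

  For (2), the ring $\pi_{0}\bS_{(p)}^{t\Sigma_{n}}$ is non-zero because
  it maps to $\widehat{H}^{0}(\Sigma_{n};\bF_{p}) = \bF_{p}$. It is a
  quotient of $\pi_{0}\bS_{(p)}^{h\Sigma_{n}}$, because the homotopy
  orbits are connective. The latter ring is local: an element is an
  endomorphism of the constant local system $\bS_{(p)}$ on
  $B\Sigma_{n}$, which is invertible exactly when its degree is a unit
  in $\bZ_{(p)}$.

  For (3), we have
  \[ \cross_{2}t_{n,p}(X,Y) \simeq \bigoplus_{i+j=n,\; i,j \geq 1}
    (\bS_{(p)} \otimes X^{\otimes i} \otimes Y^{\otimes
      j})^{t(\Sigma_{i} \times \Sigma_{j})}. \]
  If $n = p$, then all these groups have order prime to $p$. So
  $\cross_{2}t_{p,p}$ vanishes, and the polynomial functor $t_{p,p}$ is
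  linear. If $n > p$, then the summand for $(i,j) = (n-1,1)$ is non-zero
  at $(\bS,\bS)$ by (2).
\end{proof}

\begin{propn}\label{propn:linear}
  Let $n \geq 2$, let $B$ be an algebra in $\cE_{n-1}$ with
  $\partial_{k}B \simeq \bS$ as algebras for $k < n$, and let $g,g'
  \colon B \to t_{n}$ be algebra maps that agree on
  $\pi_{0}\partial_{k}$ for $2 \leq k < n$. Then $g \simeq g'$, unless
  $n$ is a prime $p$ and the composites of $g$ and $g'$ with $t_{p} \to
  t_{p,p}$ differ on $\pi_{0}\partial_{1}$.
\end{propn}
\begin{proof}
  We use the notation of the proof of Proposition~\ref{propn:rigid},
  with $E = t_{n}$. By assumption $d_{k} = 0$ for $k \geq 2$. The
  linearization $P_{1}t_{n}$ is a unital algebra with value
  $\partial_{1}t_{n}$ at $\bS$; let $v := d_{1}P_{1}t_{n}$ be its factor
  corresponding to the idempotent $d_{1}$. By \eqref{eq:coeq} the map of
  unital algebras
  \[ t_{n} \to u \times v \]
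  is an equivalence on all derivatives, and is hence an equivalence.
  Thus $v$ is a linear direct factor of the algebra $t_{n}$.

  Direct factors of $t_{n}$ correspond to idempotents in
  $\pi_{0}\map(\one,t_{n}) \cong \pi_{0}t_{n}(\bS)$. By
  Lemma~\ref{lem:tate}(1) and (2), they are therefore products of some
  of the $t_{n,p}$. By Lemma~\ref{lem:tate}(3), either $v = 0$, or $n =
  p$ is a prime and $v = t_{p,p}$. In the first case $d_{1} = 0$, so $g
  \simeq g'$ by Proposition~\ref{propn:rigid}. In the second case
  $d_{1}$ has non-zero image in $\pi_{0}\partial_{1}t_{p,p}$.
\end{proof}

\subsection{Uniqueness}\label{subsec:unique}
We can now define the invariant of a comonad of Lie type. We write
$F_{(p)} := \bS_{(p)} \otimes F$ for the localization of a functor $F$.

\begin{defn}
  For a prime $p$, let $\lambda_{p}(K)$ be the image of $x_{p,1}(K)$ in
  $\pi_{0}\partial_{1}t_{p,p} \cong \pi_{0}t_{p,p}(\bS)$. This is an
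  idempotent in a local ring, so $\lambda_{p}(K) \in \{0,1\}$. Let
  $\mathsf{P}(K)$ be the set of primes $p$ with $\lambda_{p}(K) = 1$.
\end{defn}

\begin{lemma}\label{lem:intrinsic}
  We have $\lambda_{p}(K) = 0$ if and only if $P_{p}K_{(p)} \to
  P_{1}K_{(p)}$ has a section as a map of functors. In particular,
  $\lambda_{p}(K)$ depends only on the functor $K_{(p)}$, and not on the
  chosen lift of $K$ to $\cM$.
\end{lemma}
\begin{proof}
  Comparing vertical fibres as in Proposition~\ref{propn:square}, we
  have
  \[ P_{n}K_{(p)} \simeq P_{n-1}K_{(p)} \times_{t_{n,p}} H_{n,p}. \]
  For $n < p$ the functor $t_{n,p}$ vanishes, so $P_{p-1}K_{(p)} \to
  P_{1}K_{(p)}$ has a section. As $t_{p,p}$ is linear and $p$-local, a
  map to it from $P_{p-1}K_{(p)}$ is determined by the image of $1_{1}
  \in \pi_{0}\partial_{1}K$. If $\lambda_{p}(K) = 0$, the gluing map at
  $n = p$ is therefore null, and $P_{p}K_{(p)} \to P_{p-1}K_{(p)}$ also
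  has a section. Conversely, given a section $P_{1}K_{(p)} \to
  P_{p}K_{(p)}$, its composite with the map to $H_{p,p}$ is null by
  (G4), and applying $\partial_{1}$ gives $\lambda_{p}(K) = 0$.
\end{proof}

\begin{thm}\label{thm:unique}
  If $K$ and $K'$ are convergent comonads of Lie type with
  $\mathsf{P}(K) = \mathsf{P}(K')$, then $K \simeq K'$ as comonads.
\end{thm}
\begin{proof}
  \emph{Step 1: the algebras.} We show by induction on $n$ that
  $x_{n,k}(K) = x_{n,k}(K')$ for all $k$, and that there is an
  equivalence of algebras $\phi_{n} \colon P_{n}K \to P_{n}K'$. Note
  that such an equivalence takes $1_{k}$ to $1_{k}$, since these are the
  units of the derivatives.

  For $n = 1$ both algebras are identified with $H_{1} = \id$ by the
  counits. For the inductive step, consider the two algebra maps
  \[ g_{n},\; g'_{n}\phi_{n-1} \colon P_{n-1}K \to t_{n}. \]
  They take $1_{k}$ to $x_{n,k}(K)$ and $x_{n,k}(K')$, respectively. For
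  $2 \leq k < n$ these elements agree, by Lemma~\ref{lem:recursion} and
  the inductive hypothesis. If $n = p$ is a prime, we also have
  $\lambda_{p}(K) = \lambda_{p}(K')$. By
  Proposition~\ref{propn:linear} the two maps are therefore homotopic as
  algebra maps. This gives $x_{n,k}(K) = x_{n,k}(K')$ for $k < n$, while
  $x_{n,n} = 1$ for both comonads. The pullback squares of
  Proposition~\ref{propn:square} now give $\phi_{n}$.

  By Proposition~\ref{propn:rigid}, the space of algebra equivalences
  $P_{n}K \to P_{n}K'$ is contractible for every $n$. So by
  Lemma~\ref{lem:mapsM} the $\phi_{n}$ assemble to an equivalence $\phi
  \colon K \to K'$ in $\cM$.

  \emph{Step 2: the comonad structures.} By Lemma~\ref{lem:mapsM} and
  Proposition~\ref{propn:rigid}, for every $A \in \cM$ the space
  $\Map_{\cM}(K,A)$ is discrete, and a map is determined by the images
  of the elements $1_{k}$. In particular, the non-symmetric
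  coendomorphism operad of $K$ in $(\cM,\circ)$, whose spaces of
  operations are $\Map_{\cM}(K,K^{\circ j})$ for $j \geq 0$, is an
  operad in sets. A coalgebra structure on $K$ is a map from the
  associative operad to this operad, and so it is determined by the
  homotopy classes of its counit and comultiplication.

  It remains to compare these. Both $\epsilon$ and $\epsilon'\phi$ take
  $1_{1}$ to $1$, and the higher derivatives of $\id$ vanish, so these
  maps are homotopic. By Lemma~\ref{lem:cocomp} and the naturality of
  $c_{\pi}$, the two maps
  \[ (\phi \circ \phi)\,\delta,\;\; \delta'\phi \colon K \to K' \circ K' \]
  take $1_{k}$ to elements with the same image under every $c_{\pi}$,
  namely $1_{r} \otimes \bigotimes_{s}1_{|I_{s}|}$. By (G3) these
  elements are equal, and so the two maps are homotopic. Thus $\phi$ is
  an equivalence of coalgebras in $\cM$, and hence of coalgebras in
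  $\cA$.
\end{proof}

\section{Spaces and Spectral Lie Algebras}\label{sec:appl}
We complete the classification in \S\ref{subsec:class} by showing that
every set of primes occurs. In \S\ref{subsec:recog} we translate it into
a statement about $\infty$-categories.

\subsection{The Classification}\label{subsec:class}
We now let $\Lambda$ vary, and indicate it by a subscript.

\begin{remark}\label{rmk:local}
  Suppose $\Lambda \subseteq \Lambda' \subseteq \bQ$. A convergent
  functor preserves $\Lambda'$-local objects and commutes with
  $\Lambda'$-localization, since its layers do. Restriction is therefore
  a monoidal functor $\cA_{\Lambda} \to \cA_{\Lambda'}$, which preserves
  comonads of Lie type. Precomposition with the localization identifies
  $\cA_{\Lambda'}$ with the full subcategory of $\cA_{\Lambda}$ on the
  functors with $\Lambda'$-local values, and in these terms restriction
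  is $F \mapsto \bS_{\Lambda'} \otimes F$. By
  Lemma~\ref{lem:intrinsic}, restriction does not change $\lambda_{p}$
  for a prime $p$ that is not invertible in $\Lambda'$.
\end{remark}

\begin{lemma}\label{lem:extremes}
  The set $\mathsf{P}(\Sym)$ is empty, and $\mathsf{P}(\SO)$ contains
  all primes.
\end{lemma}
\begin{proof}
  The Taylor tower of $\Sym$ splits, so the first claim follows from
  Lemma~\ref{lem:intrinsic}. For the second we may assume $\Lambda =
  \bZ_{(p)}$. If $\lambda_{p}(\SO) = 0$, then $\SO \simeq \Sym$ by
  Theorem~\ref{thm:unique}. Evaluating at $\Sigma^{2}H\bZ_{(p)}$ would
  exhibit this spectrum as a retract of
  $\Sigma^{\infty}\mathbb{CP}^{\infty}_{(p)}$. This is impossible, since
  it has non-zero mod $p$ cohomology in an odd degree.
\end{proof}

\begin{thm}\label{thm:main}
  The assignment $K \mapsto \mathsf{P}(K)$ is a bijection from
  equivalence classes of convergent comonads of Lie type to sets of
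  primes. If $K_{P}$ corresponds to $P$, then its restriction to
  $p$-local spectra is equivalent to $\SO$ for $p \in P$, and to $\Sym$
  for $p \notin P$.
\end{thm}
\begin{proof}
  Injectivity is Theorem~\ref{thm:unique}. The last statement follows
  from the same theorem over $\bZ_{(p)}$, together with
  Lemma~\ref{lem:extremes}.

  Given $P$, let $\Lambda_{1}$ be obtained from $\Lambda$ by inverting
  the primes outside $P$, and $\Lambda_{2}$ by inverting those in $P$.
  We have $\bS \simeq \bS_{\Lambda_{1}} \times_{\bS_{\bQ}}
  \bS_{\Lambda_{2}}$ and $\bS_{\Lambda_{1}} \otimes \bS_{\Lambda_{2}}
  \simeq \bS_{\bQ}$, so that
  \[ \Sp_{\Lambda} \simeq \Sp_{\Lambda_{1}} \times_{\Sp_{\bQ}}
    \Sp_{\Lambda_{2}}. \]
  Connectivity is detected in the two factors, and hence so is
  convergence. By Remark~\ref{rmk:local}, restriction thus gives an
  equivalence of monoidal $\infty$-categories
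  \[ \cA_{\Lambda} \simeq \cA_{\Lambda_{1}} \times_{\cA_{\bQ}}
    \cA_{\Lambda_{2}}. \]
  Over $\bQ$ there are no primes, so the comonads $\SO$ and $\Sym$ are
  equivalent in $\cA_{\bQ}$ by Theorem~\ref{thm:unique}. Gluing $\SO \in
  \cA_{\Lambda_{1}}$ to $\Sym \in \cA_{\Lambda_{2}}$ along such an
  equivalence gives a convergent comonad $K_{P}$.

  The conditions on the counit and on the maps $\delta_{\pi}$ can be
  checked in the two factors. The spectrum $\partial_{2}K_{P}$ is
  obtained by gluing $\bS_{\Lambda_{1}}$ to $\bS_{\Lambda_{2}}$ along an
  element of $\bQ^{\times}$. As $\bQ^{\times} = \Lambda_{1}^{\times}
  \cdot \Lambda_{2}^{\times}$, it is equivalent to $\bS$. Hence $K_{P}$
  is of Lie type, and $\mathsf{P}(K_{P}) = P$ by
  Remark~\ref{rmk:local} and Lemma~\ref{lem:extremes}.
\end{proof}

\subsection{A Recognition Principle}\label{subsec:recog}
In this subsection $\Lambda = \bZ$. We use two known comonadicity
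theorems. First, $\Sigma^{\infty}$ identifies simply connected pointed
spaces with $\SO$-coalgebras in $\Sp_{\geq 2}$
\cite{BlomquistHarper}. Second, derived indecomposables identify simply
connected spectral Lie algebras with $\Sym$-coalgebras in $\Sp_{\geq
  2}$. This is the Koszul duality of \cite{ChingHarper} and \cite[\S
14]{HeutsKD} for connected algebras, applied to the operadic shift of
the Lie operad that is connective.

\begin{cor}\label{cor:recognition}
  Let $U \colon \cX \to \Sp_{\geq 2}$ be a comonadic functor whose
  comonad is convergent and of Lie type. Let $P$ be the set of primes
  $p$ such that $\Sigma^{2}H\bF_{p}$ is not in the essential image of
  $U$. Then $\cX$ is equivalent, over $\Sp_{\geq 2}$, to the
  $\infty$-category of $K_{P}$-coalgebras. In particular, over
  $\Sp_{\geq 2}$:
  \begin{enumerate}
  \item $\cX$ is equivalent to the $\infty$-category of simply connected
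    pointed spaces if and only if $P$ contains all primes,
  \item $\cX$ is equivalent to the $\infty$-category of simply connected
    spectral Lie algebras if and only if $P$ is empty.
  \end{enumerate}
\end{cor}
\begin{proof}
  Let $K$ be the comonad of $U$. By Theorem~\ref{thm:main} and the two
  results just quoted, it suffices to show that $P = \mathsf{P}(K)$. A
  $K$-coalgebra structure on the $p$-local spectrum
  $\Sigma^{2}H\bF_{p}$ depends only on the restriction of $K$ to
  $p$-local spectra.

  If $p \notin \mathsf{P}(K)$, then this restriction is $\Sym$, and
  every $p$-local object of $\Sp_{\geq 2}$ has a trivial coalgebra
  structure. So $p \notin P$.

  If $p \in \mathsf{P}(K)$, then the restriction is $\SO$, and a
  coalgebra structure would make $\Sigma^{2}H\bF_{p}$ the suspension
  spectrum of a space. But its fundamental class $\iota$ has degree $2$
  and satisfies $\mathrm{Sq}^{3}\iota \neq 0$ for $p = 2$, and
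  $\mathrm{P}^{2}\iota \neq 0$ for odd $p$. This contradicts the
  instability of the cohomology of spaces, and so $p \in P$.
\end{proof}

\begin{remark}
  The same corollary describes the intermediate cases. Since convergent
  functors commute with localization, the gluing in the proof of
  Theorem~\ref{thm:main} is compatible with their action on $\Sp_{\geq
    2}$. The $\infty$-category of $K_{P}$-coalgebras is therefore the
  fibre product, over simply connected rational homotopy theory, of the
  simply connected spaces localized at $P$ and the simply connected
  spectral Lie algebras localized away from $P$. Thus all the homotopy
  theories we have classified arise from the two familiar ones by mixing
  along Quillen's equivalence.
\end{remark}

\end{document}
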